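\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{paraga}.}\ }

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\kk}{\mathbf k}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{\textbf{Generic Nekhoroshev theory with polynomial exponents}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an open, dense and prevalent set of real-analytic integrable Hamiltonians with $n$ degrees of freedom satisfies Nekhoroshev's estimates with exponents $a=b=n^{-C}$, where $C$ is an absolute constant. The exponents previously available for a generic Hamiltonian are at best exponentially small in $n$. The proof attaches algebraic conditions on a jet of the integrable part to any drifting solution, and counts them. We also give a counterexample to the genericity statement of Bounemoura and Niederman, which uses only linear perturbations, and we improve their exponents for Simultaneous Diophantine Morse Hamiltonians.
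\end{abstract}

\section{Introduction}

\paraga We study real-analytic Hamiltonians of the form
\[ H(\theta,I)=h(I)+f(\theta,I),\qquad (\theta,I)\in\T^n\times\R^n,\qquad |f|\le\eps . \]
Nekhoroshev \cite{Nek77} proved that if $h$ is \emph{steep} and $\eps$ is small, then all solutions satisfy
\begin{equation}\label{nek}
|I(t)-I(0)|\le\eps^b,\qquad |t|\le\exp(\eps^{-a}),
\end{equation}
for some positive exponents $a$ and $b$. Steepness is a generic property (\cite{Nek73}, see \cite{Bar25} for a modern proof). Our question is how the exponents of a generic $h$ depend on $n$.

\paraga For quasi-convex $h$ the answer is known. The exponents $a=b=1/(2n)$ were obtained in \cite{LN92} and \cite{Pos93}. After an improvement in \cite{BM11}, it was shown in \cite{ZZ17} that $a$ can be taken arbitrarily close to $1/(2(n-2))$, which matches the examples of \cite{Zha11}.

Quasi-convexity is not generic. For steep functions the best result we know is that of Guzzo, Chierchia and Benettin \cite{GCB16}: up to multiplicative constants in (\ref{nek}),
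\begin{equation}\label{gcb}
a=\frac1{2n\,\alpha_1\cdots\alpha_{n-2}},\qquad b=\frac a{\alpha_{n-1}},
\end{equation}
where the $\alpha_k$ are the steepness indices. They conjecture that this value of $a$ is optimal.

The value (\ref{gcb}) is exponentially small on an open set of Hamiltonians. Suppose that at some regular point the Hessian $Q$ of $h$ is indefinite on the hyperplane $\nabla h^\perp$, and let $v\ne0$ be an isotropic vector there. For each $k\le n-2$, this hyperplane contains a $k$-plane which contains $v$ and is $Q$-orthogonal to $v$. Hence $\alpha_k\ge2$, and (\ref{gcb}) gives at most $a=2^{1-n}/n$.

\paraga Another approach is due to Niederman \cite{Nie07} and to Bounemoura and Niederman \cite{BN12}. Theorem 2.4 of \cite{BN12} gives the exponents $a=b=\frac13(2(n+1)\tau)^{-n}$ for the class $SDM^\tau_\gamma$ recalled below. Theorem 1.2 of the same paper asserts that for any analytic $h$ and almost every $\xi\in\R^n$, the Hamiltonian $h-\xi\cdot I$ is stable with $a=b=\frac13(2n)^{-3n}$.

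This last assertion is not correct as stated. For every $\xi$, the Hamiltonian
\[ I_1I_2-\xi\cdot I+\eps\sin2\pi\theta_1 \]
has solutions with $\theta_1=0$, $I_2=\xi_1$ and $I_1=-2\pi\eps t$. The difficulty is in the proof that the class $SDM$ is prevalent: Lemma B.3 of \cite{BN12} asks for the differential of a map $\R^n\to\R^k$ to be injective, also when $k<n$. Their stability theorem for $SDM$ functions is not affected.

\paraga Our main result restores the genericity statement, with polynomials in place of linear forms, and with exponents that are polynomial in $1/n$.

\begin{theorem}\label{main}
There is an absolute constant $C$, and for each $n\ge2$ an integer $d\le n^C$, with the following property. Let $h$ be any real-analytic function near a closed ball of $\R^n$. Then for all polynomials $q$ of degree at most $d$, outside a closed set of Lebesgue measure zero, $h+q$ is exponentially stable with exponents
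\[ a=b=n^{-C}. \]
\end{theorem}

The condition we impose on $h+q$ is open in the $C^d$ topology. These exponents therefore hold on an open and dense set, which is also prevalent in the sense of \cite{HSY92}. In particular, for large $n$ the value (\ref{gcb}) is not optimal for a generic Hamiltonian in the open set described above. Some polynomial dependence on $n$ is unavoidable: by Proposition \ref{examples}, one must have $b\le1/(n+1)$ and $d\ge n$.

\paraga The product in (\ref{gcb}) allows a solution to profit from a degenerate resonance at every multiplicity. But a solution which uses a degeneracy at one multiplicity must find it again all along the longer path that it follows at the next one. The equations of the degeneracy can then be differentiated along this path, so their number is multiplied whenever the exponent deteriorates. A generic function satisfies at most $n$ independent equations at a point, and this limits the total loss. Most of the work consists in counting the equations when the successive paths are nearly parallel.

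\section{Statement of results}

\subsection{Set-up and results}

\paraga Let $n\ge2$, let $B\subset\R^n$ be an open ball centred at the origin, and let $h$ be real-analytic near $\overline B$. We write $|f|_\sigma$ for the supremum of $f$ on the complex $\sigma$-neighbourhood of $\T^n\times B$. We call $h$ \emph{exponentially stable with exponents $a,b$} if for every small $\sigma>0$ there is $\eps_0>0$ such that (\ref{nek}) holds whenever $|f|_\sigma\le\eps\le\eps_0$ and $I(0)\in\frac12B$.

\paraga Our non-degeneracy condition excludes the following configurations. Here $\Pi_\Lambda$ is the orthogonal projection onto $\Lambda$.

\begin{definition}\label{tower}
Let $P$ be a polynomial on $\R^n$. Consider a flag $\Lambda_1\subset\dots\subset\Lambda_J$ with $\dim\Lambda_l=l$, scales $0<\rho_0\le\dots\le\rho_J$ and a tolerance $A>0$. Put $X_0=\R^n$ and, for $l=1,\dots,J$,
\[ Z_l=\{x\in X_{l-1}:\ |\Pi_{\Lambda_l}\nabla P(x)|\le A\rho_{l-1}\}. \]
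If $\rho_l=\rho_{l-1}$, let $X_l=Z_l$. Otherwise, let $X_l$ be the set of $x\in Z_l$ such that, for every $r\in[0,\rho_l]$, the set $Z_l\cap(x+\Lambda_l)$ has a point at distance $r$ from $x$. We say that $P$ has a \emph{tower} at $x$ if $x\in X_J$.
\end{definition}

Fix an integer $R\ge n^2$ and put
\[ d=2+2nR,\qquad \kappa=\frac1{3n^2}. \]
Let $\mathcal P$ be the space of real polynomials of degree at most $d$ that vanish at $0$. We denote by $h_I\in\mathcal P$ the Taylor polynomial of $h(I+\cdot)-h(I)$.

Let $\mathcal T$ be the set of $(P,s)\in\mathcal P\times(0,1)$ such that $P$ has a tower at $0$, for some $J\le n$, with the coordinate flag, the tolerance $s^{-\kappa}$, and scales satisfying $\rho_0=s^R$ and $s^2\le\rho_J\le s$. Define
\[ \Sigma_0=\{P:\ (P,0)\in\overline{\mathcal T}\},\qquad \Sigma=\{P\circ O:\ P\in\Sigma_0,\ O\in O(n)\}. \]
By the Tarski--Seidenberg theorem these sets are semi-algebraic, and $\Sigma$ is closed.

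\begin{theorem}\label{stab}
If $h_I\notin\Sigma$ for all $I\in\overline B$, then $h$ is exponentially stable with exponents $a=(28n^5R)^{-1}$ and $b=(3R)^{-1}$.
\end{theorem}

\begin{theorem}\label{codim}
There is an absolute constant $C_0$ such that, if $R\ge n^{C_0}$, then $\Sigma$ has codimension greater than $n$ in $\mathcal P$.
\end{theorem}

Theorem \ref{main} follows, with $R=n^{C_0}$ and $C=C_0+10$. Indeed, the set of $q\in\mathcal P$ for which $h+q$ violates the hypothesis of Theorem \ref{stab} is closed. It is the image of $\overline B\times\Sigma$ under the smooth map $(I,P)\mapsto(P-h_I)_{-I}$, so it has measure zero.

\paraga Following \cite{BN12}, we write $h\in SDM^\tau_\gamma(B)$ if the following holds. For every integer $L\ge1$, every subspace $\Lambda$ whose orthogonal complement is spanned by integer vectors with $|k|_1\le L$, and every $I\in B$,
\[ |\Pi_\Lambda\nabla h(I)|\le\gamma L^{-\tau}\ \Longrightarrow\ |\Pi_\Lambda\nabla^2h(I)y|>\gamma L^{-\tau}|y|\quad\text{for all }y\in\Lambda\setminus\{0\}. \]
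The first steps of our proof also improve Theorem 2.4 of \cite{BN12}, for all $n\ge2$ and $\tau\ge2$.

\begin{theorem}\label{sdm}
If $h\in SDM^\tau_\gamma(B)$, then $h$ is exponentially stable with exponents $a=(8n^2(\tau+1))^{-1}$ and $b=1/4$.
\end{theorem}

The next examples show the limits of Theorem \ref{main}.

\begin{proposition}\label{examples}
Let $h_*=\sum_{m=1}^{n-1}I_{m+1}I_1^m$.
\begin{itemize}
\item[(i)] If $q$ is a small enough polynomial of degree at most $n-1$, then $h_*+q$ is not exponentially stable, for any exponents.
\item[(ii)] No function close enough to $h_*+I_1^{n+1}$ in the $C^{n+1}$ topology is exponentially stable with $b>1/(n+1)$.
\end{itemize}
\end{proposition}

\subsection{Comments and prospects}

\paraga One would like to know whether a generic Hamiltonian has a time exponent of order $1/n$, as in the quasi-convex case. We do not prove this. Our argument gives $C=42000$, which we have not tried to reduce, so Theorem \ref{main} improves on (\ref{gcb}) only for large $n$. Nor do we decide whether (\ref{gcb}) is attained by some exceptional steep functions.

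\paraga Proving genericity through a semi-algebraic set of jets is the method of \cite{Nek73}. Following each solution separately, instead of partitioning the action space, is an idea we take from \cite{Nie07} and \cite{BN12}. Unlike \cite{BN12}, we use a normal form with small divisors, that of \cite{Pos93}. Lemma \ref{slice} is an algebraic form of the Jacobian argument by which Katz and Rogers \cite{KR18} bound the number of directions of tubes in a semi-algebraic set. The proof of (\ref{B}) uses the familiar antidiagonal initial terms of determinants.

\paraga Theorems \ref{stab} and \ref{sdm} are proved in Section \ref{s3}, and Theorem \ref{codim} in Section \ref{s4}. The inequalities used there are established in Appendix \ref{appA}, and Proposition \ref{examples} in Appendix \ref{appB}. For the standard facts on semi-algebraic sets and real closed fields we refer to \cite{BCR98}. The norm $|\cdot|$ is Euclidean, and $x_+=\max(x,0)$.

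\section{Proof of Theorems \ref{stab} and \ref{sdm}}\label{s3}

In this section the constants $C_1,C_2,\dots$ do not depend on $\eps$, on $f$ or on the solution, and $\eps$ is small. We treat positive times, the other case being the same.

\subsection{Analytical part}

\paraga We use the Normal Form Lemma of \cite[p.~192]{Pos93}, with unspecified constants. It is also restated in Section 3 of \cite{ZZ17}.

\begin{lemma}[P\"oschel]\label{nf}
There is $C_1\ge1$ with the following property. Let $\Lambda$ be a subspace spanned by integer vectors, $D\subset B$, $K\ge C_1$, $0<\alpha\le1$ and $r=\alpha/(C_1K)$. Assume that $\eps\le\alpha r/(C_1K)$, and that $|k\cdot\nabla h|\ge\alpha$ on $D$ for all $k\in\Z^n\setminus\Lambda$ with $|k|_1\le K$.

Then there is a real-analytic symplectic transformation $\Psi$, defined for $\dist(I,D)<r/2$ and $|\mathrm{Im}\,\theta|<1/C_1$, which moves the actions by at most $C_1K\eps/\alpha$ and satisfies $H\circ\Psi=h+g+f_*$. The Fourier modes of $g$ lie in $\Lambda$, and $|f_*|\le C_1\eps e^{-K/C_1}$.
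\end{lemma}

\paraga Assume from now on that $K\ge C_1$ and $3C_1K\sqrt\eps\le\alpha\le1$. Fix a solution with $I(t)\in B$ on a compact interval $T_*$ of length at most $\exp(K/2C_1)$.

A \emph{$K$-space} is a subspace spanned by integer vectors with $|k|_1\le K$. For a compact interval $T\subset T_*$, let $\Lambda(T)$ be the span of those $k\in\Z^n$ with $|k|_1\le K$ that satisfy $|k\cdot\nabla h(I(t))|<\alpha$ for some $t\in T$. Put
\[ \Delta(T)=\max(\alpha,\diam I(T)). \]

\begin{lemma}\label{plane}
There is a constant $C_2$ such that, with $\Theta=C_2K^n$, for all $t,t'\in T$,
\[ \dist(I(t')-I(t),\Lambda(T))\le\alpha,\qquad |\Pi_{\Lambda(T)}\nabla h(I(t))|\le\Theta\Delta(T). \]
\end{lemma}

\begin{proof}
Apply Lemma \ref{nf} to $D=I(T)$ and $\Lambda=\Lambda(T)$. The map $\Psi$ moves the actions by at most $r/9$. Its real image is therefore open and closed in the connected set $\{\dist(I,D)<r/4\}$, so it contains the piece of orbit under consideration. In the new coordinates, the component of $\dot I$ orthogonal to $\Lambda$ is $O(\eps e^{-K/C_1})$. The total displacement orthogonal to $\Lambda$ is thus at most $2r/9+O(\eps)\le\alpha$.

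Next choose a basis $k_1,\dots,k_j$ of $\Lambda$ among the vectors that define it. On $I(T)$ we have $|k_i\cdot\nabla h|=O(K\Delta(T))$. The Gram determinant is a positive integer, so the vectors of the dual basis have norm at most $K^{j-1}$. This gives the second estimate.
\end{proof}

\subsection{Geometric part}

\paraga Call a pair $(T,\Lambda)$ \emph{admissible} if $\Lambda$ is a $K$-space, $|\Pi_\Lambda\nabla h|\le\Theta\Delta(T)$ on $I(T)$, and either $T$ is a point or $\Lambda(T)\subset\Lambda$. By Lemma \ref{plane}, $(T,\Lambda(T))$ is admissible. For any admissible pair and any $t\in T$, the set $I(T)$ lies within $\alpha$ of $I(t)+\Lambda$. In particular $\Delta(T)=\alpha$ if $\Lambda=\{0\}$.

\begin{lemma}\label{cover}
Let $(T,\Lambda)$ be admissible, $\Lambda\ne\{0\}$ and $t\in T$. There are a compact interval $T_t$ with $t\in T_t\subset T$, and a hyperplane $\Lambda_t$ of $\Lambda$, such that both $(T_t,\Lambda)$ and $(T_t,\Lambda_t)$ are admissible.
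\end{lemma}

\begin{proof}
If $T$ is a point or $\Lambda(T)\ne\Lambda$, take $T_t=T$. Otherwise put $T^\lambda=T\cap[t-\lambda,t+\lambda]$. If $\Lambda(T^0)=\Lambda$, take $T_t=\{t\}$. In the remaining case, since resonance is defined by a strict inequality, the set of $\lambda$ with $\Lambda(T^\lambda)=\Lambda$ is an open half-line $(\lambda_*,\infty)$. Take $T_t=T^{\lambda_*}$. The bound on $\Pi_\Lambda\nabla h$ follows from Lemma \ref{plane} by letting $\lambda$ decrease to $\lambda_*$.

In all cases $(T_t,\Lambda)$ is admissible, and either $T_t$ is a point or $\Lambda(T_t)$ is a proper subspace of $\Lambda$. Let $\Lambda_t$ be a $K$-space of codimension one in $\Lambda$, chosen to contain $\Lambda(T_t)$ in the second case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sdm}]
We may assume $\gamma\le1$. Put
\[ K=\eps^{-1/(7n^2(\tau+1))},\quad \alpha=3C_1K\sqrt\eps,\quad \nu=\gamma(n\lfloor K\rfloor^n)^{-\tau},\quad \Delta_j=\alpha(C_3\Theta/\nu)^j, \]
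with $C_3$ large. Then $\Delta_n=O(\eps^{9/28})$, and $\Delta_n=o(\nu)$. By Cramer's rule, the $SDM$ condition applies to every $K$-space with $\gamma L^{-\tau}=\nu$.

We show by induction that $\Delta(T)\le\Delta_j$ for every admissible pair with $\dim\Lambda=j$. By Lemma \ref{cover} and the induction hypothesis, $|\Pi_\Lambda\nabla h|\le\Theta\Delta_{j-1}\le\nu$ on $I(T)$. For $y=I(t')-I(t)$ with $t,t'\in T$, Taylor's formula then gives
\[ \nu|y|\le2\Theta\Delta_{j-1}+C_4\alpha+C_4|y|^2, \]
where $C_4$ does not depend on $C_3$. For $C_3$ large this excludes $|y|=\Delta_j$, so $|y|<\Delta_j$ by continuity. Thus $\Delta(T_*)\le\Delta_n\le\eps^{1/4}$. The solution cannot leave $B$ before the time $\exp(K/2C_1)$, which exceeds $\exp(\eps^{-a})$.
\end{proof}

\paraga We turn to Theorem \ref{stab}. Set
\[ s=\eps^{1/3R},\qquad \alpha=s^R,\qquad K=s^{-1/9n^5},\qquad G=K^{2n^2}. \]
Suppose that a solution violates (\ref{nek}). Let $T_*=[0,t_*]$, where $t_*$ is the first time at which $x(t)=I(t)-I(0)$ has norm $s/2$. Then $t_*\le\exp(K/2C_1)$.

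Put $P=h_{I(0)}$. Since $d>R$, we have $|\nabla P(x(t))-\nabla h(I(t))|\le\alpha$ on $T_*$. Let $M\ge1$ bound the Hessians of all the polynomials $h_I$, $I\in\overline B$, on the unit ball. Put $A_j=\Theta G^n+2^jM$.

\begin{proposition}\label{build}
Let $(T,\Lambda)$ be admissible and $j=\dim\Lambda$. Then $P$ has a tower at a point within $(2^j-1)\alpha$ of $x(T)$, with tolerance $A_j$. Its flag consists of $K$-spaces and ends with $\Lambda$. Its scales have the form $2^m\alpha$, $m\in\mathbb N$, and satisfy
\[ \rho_0=\alpha,\qquad G^{-j}\Delta(T)\le\rho_j\le\Delta(T). \]
\end{proposition}

\begin{proof}
We use two properties of Definition \ref{tower}.

First, the sets $Z_j\cap(x+\Lambda_j)$ form a semi-algebraic family with respect to all the parameters. Their number of connected components is therefore at most some $N_0=N_0(n,d)$.

Second, all the points that witness a tower considered here lie in the unit ball. By induction on $l$, translating such a point of $X_l$ or $Z_l$ by at most $\lambda\rho_0$, with $\lambda\le2^n$, gives a point of the same set for the tolerance $A+M\lambda$.

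The case $j=0$ is clear. Let $j\ge1$ and $\Delta=\Delta(T)$. For $t\in T$, apply the induction hypothesis to the pair $(T_t,\Lambda_t)$ of Lemma \ref{cover}. We get a tower at a point $y_t$, with top scale $\rho_{j-1}^t$. As $(T_t,\Lambda)$ is admissible,
\[ |\Pi_\Lambda\nabla P(y_t)|\le\Theta\Delta(T_t)+2^{j-1}M\alpha\le A_{j-1}\rho^t_{j-1}. \]
So $y_t\in Z_j$, with tolerance $A_{j-1}$, for the flag completed by $\Lambda$. If $\Delta(T_t)\ge\Delta/G$ for some $t$, we conclude by taking this point and $\rho_j=\rho^t_{j-1}$.

Assume now that $\Delta(T_t)<\Delta/G$ for all $t$. Then $\Delta=\diam x(T)$. The flag and the scales attached to $t$ can take at most
\[ N_1=(2K+1)^{n^2}\big(1+\log_2(1/\alpha)\big)^n \]
values. Let $N_2=N_0\lceil N_1\rceil+1$, so that $2^{n+3}N_2\le G$. Choose $N_2$ times in $T$ whose images $x(t)$ are at mutual distances at least $\Delta/N_2$. Among them, $N_0+1$ have the same flag and the same scales.

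Project the corresponding points $y_t$ onto a fixed plane $x(t_0)+\Lambda$, with $t_0\in T$. Each moves by at most $2^{j-1}\alpha$. The projected points thus belong to $Z_j$ for the tolerance $A_j$, and lie within $(2^j-1)\alpha$ of $x(T)$. Each is within $2^j\Delta/G$ of its own $x(t)$, so their mutual distances are at least $\Delta/2N_2$.

Two of these points lie in the same connected component of $Z_j\cap(x(t_0)+\Lambda)$. Either of them belongs to $X_j$ if we choose $\rho_j=2^m\alpha$ in $(\Delta/4N_2,\Delta/2N_2]$. This scale exceeds $\Delta/G>\rho_{j-1}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Apply Proposition \ref{build} to $(T_*,\Lambda(T_*))$, for which $s/2\le\Delta(T_*)\le s$. We obtain a tower at a point $y$ with $|y|\le s$. Its tolerance is at most $K^{3n^3}=s^{-\kappa}$, and its top scale lies in $[s^2,s]$. Hence $(P_y\circ O,s)\in\mathcal T$ for some $O\in O(n)$.

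If this happened for a sequence $\eps\to0$, we could assume that $I(0)\to I_*\in\overline B$ and $O\to O_*$. Then $h_{I_*}\circ O_*\in\Sigma_0$, contrary to the hypothesis.
\end{proof}

\section{Proof of Theorem \ref{codim}}\label{s4}

Since $\dim O(n)=n(n-1)/2$, it suffices to prove that the codimension $c_*$ of $\Sigma_0$ exceeds $n(n+1)/2$. We assume that $c_*\le n(n+1)/2$, and deduce that $R<n^{C_0}$.

\subsection{A generic tower}

\paraga The set $\Sigma_0$ contains the graph of a semi-algebraic map over an open box in $e=\dim\Sigma_0$ of the coordinates. Order the field $\R(\mu_1,\dots,\mu_e)$ so that $\mu$ lies in this box. Let $P^0$ be the point of the graph above $\mu$. Its coefficients lie in the real closure of $\R(\mu)$.

Puiseux series in $s$ over a real closed field form a real closed field. By the curve selection lemma, there is a polynomial $P$ with such series as coefficients, equal to $P^0$ up to terms of positive order, such that $(P,s)\in\mathcal T$. Let $\rho_0,\dots,\rho_J$ be the scales of its tower, and let $\Lambda_l$ now denote the coordinate flag. With $\ord$ the order in $s$, put $u_l=\ord\rho_l$ and $U_l=u_{l-1}-\kappa$. Then
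\[ R=u_0\ge u_1\ge\dots\ge u_J,\qquad 1\le u_J\le2 . \]

Adjoin successively transcendental elements $t_J,\dots,t_1$ of $(0,1)$, taking the real closure each time, and call $\kk$ the resulting field. By the transfer principle we can choose points $y_J=0,y_{J-1},\dots,y_0$ with
\[ y_{l-1}\in Z_l\cap(y_l+\Lambda_l),\qquad |y_{l-1}-y_l|=\begin{cases}t_l\rho_l&\text{if }\rho_l>\rho_{l-1},\\0&\text{otherwise,}\end{cases} \]
where the coefficients of $y_{l-1}$ are algebraic over $\R(\mu,t_l,\dots,t_J)$.

Let $\OO$ be the ring of Puiseux series over $\kk$ of non-negative order. The derivations $\partial_{\mu_a}$ and $\partial_{t_k}$ extend uniquely to $\kk$, and they commute. They act on series coefficientwise, so they never decrease the order.

Put $\phi=y_0$, $\omega=\nabla P(\phi)$ and $Q=\nabla^2P(\phi)$. Since $\ord(\phi-y_{l-1})\ge u_{l-1}$, we have
\begin{equation}\label{omega}
\ord\omega_l\ge U_l,\qquad 1\le l\le J.
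\end{equation}

Call $k$ a \emph{jump} if $u_k<u_{k-1}$. For a jump, $\partial_{t_k}\phi=\sum_{l\le k}\partial_{t_k}(y_{l-1}-y_l)$ lies in $\Lambda_k$. The term $l=k$ has order exactly $u_k$, as one sees by differentiating $|y_{k-1}-y_k|^2=t_k^2\rho_k^2$. The other terms have larger order. Thus
\[ \partial_{t_k}\phi=s^{u_k}v_k,\qquad v_k\in\Lambda_k,\qquad \ord v_k=0 . \]
Let $w_{k,i}\in[0,\infty]$ be the least order of the components of $v_k$ of index greater than $i$. It measures how nearly parallel to $\Lambda_i$ the $k$-th path is.

\paraga All modules below are finitely generated, and all exponents are rational. A submodule $N$ of a free $\OO$-module has the form $\bigoplus s^{a_i}\OO e_i$ in a suitable basis, with $0\le a_i\le\infty$. We define its \emph{colength} and its truncated colength by
\[ \col(N)=\sum a_i,\qquad \col_U(N)=\sum\min(a_i,U). \]

Put $m_j=2+2jR$. Let $E_j$ be the free module spanned by the monomials in $x_1,\dots,x_j$ of degree between $2$ and $m_j$, and let $\mathrm{pr}_j$ be the projection of polynomials onto $E_j$. Recall that $P_\phi=P(\phi+\cdot)-P(\phi)$. Let $\mathcal M_j\subset E_j$ be spanned by the elements $\mathrm{pr}_j(\partial_{\mu_a}(P_\phi))$, $1\le a\le e$, and let $Q_j$ be the upper left $j\times j$ block of $Q$. Define
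\[ \ell_j(U)=\col_U(\mathcal M_j),\qquad \delta_j(U)=\col_U(Q_j\OO^j). \]
Informally, $\ell_j(U)/U$ is the number of equations satisfied, up to errors $s^U$, by the nonlinear part of the jet of $P$ at $\phi$ along $\Lambda_j$.

The function $\ell_j(U)$ is non-decreasing in $j$, because $\mathrm{pr}_i$ maps $E_j$ onto $E_i$ and $\mathcal M_j$ onto $\mathcal M_i$ for $i\le j$. It is non-decreasing and concave in $U$, and it vanishes at $U=0$. Finally, $P_\phi$ reduces to $P^0$ at $s=0$, and the Jacobian of $P^0$ with respect to $\mu$ has rank $e$. Hence
\begin{equation}\label{top}
\ell_j(U)\le c_*U .
\end{equation}

\begin{proposition}\label{ineq}
For $1\le j\le J$ and $U>0$,
\begin{equation}\label{B}
\sum_{l\le j}\delta_l(U)\le2\ell_j(U).
\end{equation}
Let $k$ be a jump. For $1\le i\le J$ and $U>0$,
\begin{equation}\label{Q}
\delta_i(U)\ge\min(w_{k,i},\,U_i-u_k,\,U).
\end{equation}
If $0\le i<k\le j$, $w=w_{k,i}<\infty$ and $u_k\le U\le R$, then
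\begin{equation}\label{T}
\ell_i(U)\le\ell_j(u_k+w)+\delta_j(u_k+w)+w+2\sum_{l\le j}(U-U_l)_+ .
\end{equation}
If $1\le i\le l\le k$, then
\begin{equation}\label{S}
(l-i+1)\min(w_{k,i},\,U_l-u_k)\le\ell_k(u_k)+(k-l)u_k+\kappa .
\end{equation}
\end{proposition}

The proof is given in Appendix \ref{appA}. Inequality (\ref{T}) is the multiplication of equations described in the introduction. Up to error terms, it says that the colength present at the accuracy $s^U$ is still present at the coarser accuracy $s^{u_k}$. The three other inequalities control the errors caused by nearly parallel paths.

\subsection{Counting the equations}

\paraga For $x\ge u_J$, let
\[ j(x)=\min\{j:\ u_j\le x\},\qquad c(x)=\ell_{j(x)}(x)/x . \]
The function $c$ is non-increasing, and it vanishes for $x\ge R$. If $x<R$, then $j(x)$ is a jump. Note that $3n^2\kappa=1\le x$. If $c(x)\le c$ and $j\le j(x)$, concavity gives
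\begin{equation}\label{conc}
\ell_j(U)\le c\max(U,x),\qquad \ell_j(U+y)\le\ell_j(U)+cy\quad\text{for }U\ge x,\ y\ge0 .
\end{equation}

\begin{lemma}\label{base}
If $c(x)\le32$, then $R\le66\cdot34^{64}\,x$.
\end{lemma}

\begin{proof}
Let $k\le j(x)$ be a jump. Inequality (\ref{S}) with $i=l=k$ gives $u_{k-1}\le34\max(u_k,x)$. By (\ref{Q}) with $i=k$ and (\ref{B}), the numbers $\min((u_{k-1}-u_k-\kappa)_+,x)$, for $k\le j(x)$, have sum at most $64x$. So at most $64$ of the gaps $u_{k-1}-u_k$ exceed $x+\kappa$, and the other gaps have sum at most $65x$. The bound follows by going from $u_{j(x)}\le x$ to $u_0=R$.
\end{proof}

\begin{lemma}\label{decay}
Let $N=8208$. If $c\ge32$ and $c(x)\le c$, there is an integer $\Gamma\in[2,c]$ such that $c(\Gamma^Nx)\le c/\Gamma$.
\end{lemma}

\begin{proof}
Call a pair $(y,L)$ \emph{sparse} if $j(y)-j(L^4y)+1\le c/L$. This implies $L\le c$. Put $x_a=2^{16a}x$.

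\medskip
\emph{First case: $(x_a,16)$ is sparse for some $a\in\{0,\dots,512\}$.} Define $L_m=16^{2^m}$, $z_0=x_a$ and $z_{m+1}=L_m^4z_m$. Let $m\ge1$ be the first index for which $(z_m,L_m)$ is not sparse, and put
\[ L=L_{m-1},\quad y=z_{m-1},\quad Y=z_m=L^4y,\quad Y'=z_{m+1},\quad \Gamma=\sqrt L . \]
Then $4\le\Gamma\le c$ and $Y'\le L^{16}x_a\le\Gamma^Nx$. It suffices to prove $c(Y')\le c/\Gamma$, and we may assume $Y'<R$. Let $k=j(y)$, $l=j(Y)$ and $i=j(Y')$, so that
\[ k-l\le c/L,\qquad l-i+1>c/L^2 . \]

By (\ref{conc}), the right-hand side of (\ref{S}) is at most $2cy$. Hence $\min(w_{k,i},U_l-u_k)<2L^2y$. But $U_l-u_k>Y-\kappa-y>2L^2y$. Therefore $w=w_{k,i}<2L^2y$, and in particular $i<k$.

Apply (\ref{T}) with $j=k$ and $U=Y$. We have $\delta_k\le2\ell_k$ by (\ref{B}), and the sum in (\ref{T}) is at most $(k-l)Y+n\kappa$. Thus
\[ \ell_i(Y)\le9cL^2y+2L^2y+\frac{2cY}L+y\le\frac{3cY}L . \]
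So $c(Y')\le\ell_i(Y)/Y\le3c/L\le c/\Gamma$.

\medskip
\emph{Second case: none of these pairs is sparse.} Put $b=\lfloor c/16\rfloor\ge c/32$. For $0\le a\le512$, each set of indices $(j(x_{a+1}),j(x_a)]$ has at least $b$ elements. By (\ref{B}), $\sum_{l\le j(x)}\delta_l(x)\le2cx$. Among the $128$ values $a=1,5,\dots,509$, there is therefore one for which
\[ \sum_{j(x_{a+4})<l\le j(x_a)}\delta_l(x)\le\frac{cx}{64}\le\frac{bx}2 . \]
Put $X=x_{a+1}$ and $Y=x_{a+2}$, and note that $Y<R$. Cut this range of indices into blocks of $b$ consecutive indices, starting from the largest and discarding an incomplete last block. In each block choose an index minimizing $\delta_l(x)$. Stopping at the first chosen index which is at most $j(Y)$, we obtain $j_0>\dots>j_m$ with
\[ j(x)>j_0>j(X),\qquad j(Y)\ge j_m>j(x_{a+4}),\qquad j_r-j_{r+1}\le2b . \]
The numbers $\epsilon_r=\delta_{j_r}(x)$ have sum at most $x/2$. In particular the truncation at $x$ is not reached, so $\delta_{j_r}(U)\le\epsilon_r$ for all $U$.

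Let $Y_r=u_{j_r}$ for $r<m$, and $Y_m=Y$. This sequence is non-decreasing, and $x<Y_0\le X$. We claim that for $r<m$,
\begin{equation}\label{step}
\ell_{j_{r+1}}(Y_{r+1})\le\ell_{j_r}(Y_r)+(c+1)\epsilon_{r+1}+\epsilon_r+4b(Y_{r+1}-Y_r)+(c+2n)\kappa .
\end{equation}
Write $j=j_r$, $i=j_{r+1}$, $u=Y_r$ and $U=Y_{r+1}$, and note that $u_{i-1}\ge U$. If $U-u\le\epsilon_{r+1}+\kappa$, the claim follows from $\ell_i\le\ell_j$ and (\ref{conc}).

Otherwise $U_i-u>\epsilon_{r+1}$. The index $k=j(u)\le j$ is a jump with $u_k=u$, and (\ref{Q}), truncated at $x$, gives $w_{k,i}\le\epsilon_{r+1}$. So $i<k$, and we can apply (\ref{T}). The sum there is at most $2b(U-u)+n\kappa$, and (\ref{conc}) gives the claim.

Summing (\ref{step}) over at most $n$ values of $r$, we find
\[ \ell_{j_m}(Y)\le cX+\frac{(c+2)x}2+4bY+n(c+2n)\kappa\le3cX+\frac{cY}4\le\frac{cY}2 . \]
Hence $c(x_{a+4})\le c/2$. Since $x_{a+4}\le2^Nx$, we can take $\Gamma=2$.
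\end{proof}

\begin{proof}[Proof of Theorem \ref{codim}]
Let $c_0=\max(32,n(n+1)/2)\le n^5$. By (\ref{top}), $c(u_J)\le c_0$. Starting from $x=u_J$ and $c=c_0$, apply Lemma \ref{decay} as long as $c\ge32$, replacing $(x,c)$ by $(\Gamma^Nx,c/\Gamma)$. The value of $c$ remains at least $1$, so the product of the factors $\Gamma$ is at most $c_0$. We reach some $x\le2c_0^N$ with $c(x)\le32$. By Lemma \ref{base},
\[ R\le132\cdot34^{64}\,n^{5N}<n^{C_0},\qquad C_0=5N+333 . \qedhere \]
\end{proof}

\appendix

\section{Proof of Proposition \ref{ineq}}\label{appA}

Any finite set of Puiseux series of non-negative order lies in a discrete valuation ring $\kk[[s^{1/q}]]$, where $\col$ is the length of the quotient divided by $q$. Consequently, colengths add in exact sequences, and they do not increase under surjective maps. Adding to $N$ a generator $y$ with $s^Uy\in N$ lowers $\col(N)$ by at most $U$.

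\subsection{The Hessian}

\begin{proof}[Proof of (\ref{Q})]
Differentiating (\ref{omega}) with respect to $t_k$ gives
\begin{equation}\label{ker}
\ord\Pi_{\Lambda_i}Qv_k\ge U_i-u_k .
\end{equation}
We may assume $w_{k,i}>0$. Then $\Pi_{\Lambda_i}v_k$ has order $0$, and its image under $Q_i$ has order at least $\min(w_{k,i},U_i-u_k)$. One of the elementary divisors of $Q_i$ has at least this order.
\end{proof}

\begin{proof}[Proof of (\ref{B})]
Adjoin to $\kk$ the entries of an indeterminate symmetric $j\times j$ matrix $Z$, and put $F=Q_j+s^UZ$. List the entries of $F$ as $f_1,f_2,\dots$, in the order
\[ F_{1j},F_{1,j-1},\dots,F_{11},\ F_{2j},\dots,F_{22},\ \dots,\ F_{jj}. \]
The derivatives of $F$ with respect to $\mu$ and $Z$ span a module of colength at most $\ell_j(U)$. Choose a triangular basis of this module. We get derivations $D_a$, which are $\OO$-linear combinations of these partial derivatives, such that
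\[ D_af_b=0\quad\text{for }b>a,\qquad \sum_a\ord D_af_a\le\ell_j(U). \]

If a real polynomial $G$ involves only the $f_b$ with $b\ge a$, then $D_a(G(f))=\partial_aG(f)\,D_af_a$. As $D_a$ does not decrease orders,
\[ \ord G(f)\le\ord\partial_aG(f)+\ord D_af_a . \]
Apply this repeatedly, differentiating in $f_1$ until this variable disappears, then in $f_2$, and so on. For any real polynomial $G\ne0$ we obtain $\ord G(f)\le\sum_an_a\ord D_af_a$, where $\prod f_a^{n_a}$ is its lexicographic leading monomial.

Take for $G$ the product of the leading principal minors of $F$. The leading monomial of the $l$-th minor is $\prod_{p+q=l+1}F_{pq}$. These monomials involve disjoint sets of variables, so all $n_a\le2$. Hence $\ord G(f)\le2\ell_j(U)$. On the other hand, the $l$-th minor has order at least $\delta_l(U)$, because $F\equiv Q_j$ modulo $s^U$.
\end{proof}

\subsection{Moving along a path}

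\paraga Fix a jump $k$ and write $u=u_k$. We need a second point on the $k$-th path. Let $\kk'=\kk((\xi))$, and let $\OO'\supset\OO$ be the corresponding ring of Puiseux series. Taylor's formula
\[ f\mapsto f'=\sum_{m\ge0}\frac{\xi^m}{m!}\,\partial_{t_k}^mf \]
defines a second embedding of $\OO$ in $\OO'$. It preserves orders and colengths, commutes with the $\partial_{\mu_a}$, and fixes $P$. Moreover,
\[ \ord(f'-f)=\ord\partial_{t_k}f . \]
When this order is finite, the leading coefficient of $f'-f$ is a non-zero series in $\xi$ without constant term, so it is transcendental over $\kk$.

Put $\eta=\phi'-\phi\in\Lambda_k$. Its components have the same orders as those of $s^uv_k$. We also have
\begin{equation}\label{val}
\ord P_\phi(\eta)=\ord\big(P(\phi')-P(\phi)\big)=\ord(s^u\omega\cdot v_k).
\end{equation}
Let $D$ be one of the $\partial_{\mu_a}$, and let $q=D(P_\phi)$, so that $q'=D(P_{\phi'})$. Applying $D$ to the identity $P_\phi(\eta+x)=P_{\phi'}(x)+P_\phi(\eta)$ gives
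\begin{equation}\label{move}
q(\eta+x)=q'(x)+D\big(P_\phi(\eta)\big)-D\eta\cdot\nabla P(\phi'+x).
\end{equation}

\begin{lemma}\label{slice}
Let $N$ be a submodule of the module of polynomials over $\OO$, in $x_1,\dots,x_j$, of degree at most $\bar m$, where $\bar m\ge m+2R$. Let $\zeta\in\OO'$ have order $W>0$ and a leading coefficient transcendental over $\kk$. Assume that $\col_W(N)\le2RW$.

Let $\pi$ be an $\OO'$-linear map from polynomials to a free module, which depends only on the restriction to $\{x_r=\zeta\}$. Assume that $\pi$ is onto when restricted to the polynomials of degree at most $m$ that do not involve $x_r$. Then the $\OO'$-span of $\pi(N)$ has colength at most $\col_W(N)$.
\end{lemma}

\begin{proof}
Let $p\le2R$ be the number of elementary divisors of $N$ of order at least $W$. There is a direct summand $N_0$ of corank $p$ in which $N\cap N_0$ has colength $\col_W(N)-pW$.

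Write $z=x_r$. Let $V$ be the module of polynomials of degree at most $m$ in the other variables, and let $E$ be the module of polynomials in $z$ of degree at most $2R$ with coefficients in $V$. Then $N_1=N_0\cap E$ is the kernel of a surjection $\vartheta:E\to\OO^{\bar p}$ with $\bar p\le p$. The colength of $N\cap N_1$ in $N_1$ is at most $\col_W(N)-pW$. It therefore suffices to show that, over $\OO'$, evaluation at $z=\zeta$ maps $N_1$ to a submodule of $V$ of colength at most $\bar pW$.

Both $\vartheta$ and the evaluation are surjective. So this colength equals the colength of the sum of their kernels, and hence that of the image of
\[ g\longmapsto\vartheta\big((z-\zeta)g\big),\qquad g\in E,\quad \deg_zg<2R . \]
The $\bar p\times\bar p$ minors of this map are polynomials in $\zeta$, of degree at most $\bar p$, with coefficients in $\OO$.

At least one of these polynomials has a coefficient of order $0$. Otherwise, at $s=0$ and for every $\zeta_0\in\kk$, some non-zero combination of the components of $\vartheta$ would factor through the evaluation at $\zeta_0$. Such forms, taken at $\bar p+1\le2R+1$ distinct points, are linearly independent, which is impossible in a space of dimension $\bar p$.

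By the transcendence assumption, $\ord\sum a_i\zeta^i=\min(\ord a_i+iW)$ for $a_i\in\OO$. So this minor has order at most $\bar pW$.
\end{proof}

\paraga In the two applications below, $N$ will satisfy $\col_W(N)\le(1+j)W+\ell_j(W)$. By (\ref{top}) this is at most $2RW$, since $R\ge n^2$. The generators of $N$ will be polynomials restricted to $\Lambda_j$ and truncated at degree $m_j\ge m+2R$. As $\ord\eta\ge1$, this truncation changes the Taylor coefficients at $\eta$ of degree at most $m$ only by terms of order at least $2R$. Such errors belong to the modules $\mathcal L$ used below, so we can ignore them.

\begin{proof}[Proof of (\ref{T})]
Put $W=u+w$, and choose $r\in(i,k]$ with $\ord\eta_r=W$. Let $N$ be generated by the following polynomials, where $a\le e$ and $l\le j$:
\[ \partial_{\mu_a}(P_\phi),\qquad s^{U_l}x_l,\qquad p_l=\partial_lP(\phi+\cdot)-\omega_l . \]
By (\ref{omega}), the linear parts of the first generators are combinations of the second ones, so $N\supset\mathcal M_j$. The linear parts of the $p_l$ are the columns of $Q_j$. Counting $W$ for the constant term, we get
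\[ \col_W(N)\le W+\delta_j(W)+\ell_j(W). \]

Apply Lemma \ref{slice} with $\zeta=\eta_r$, $m=m_i$ and
\[ \pi(p)=\Big(p(\eta),\ \big(\partial_lp(\eta)\big)_{l\le j,\ l\ne r},\ \mathrm{pr}_i\big(p(\eta+\cdot)\big)\Big). \]
Let $\mathcal M_i'$ be the span of the image of $\mathcal M_i$ under $f\mapsto f'$, and put
\[ \mathcal L=s^{U_j+u}\OO'\ \oplus\bigoplus_{l\le j,\ l\ne r}s^{\min(U,U_l)}\OO'\ \oplus\ \big(\mathcal M_i'+s^UE_i\otimes\OO'\big). \]
Clearly $\pi(s^{U_l}x_l)\in\mathcal L$. For $q=D(P_\phi)$, formula (\ref{move}) reads
\[ q(\eta+x)=q'(x)+\Big[D\big(P_\phi(\eta)\big)-D\eta\cdot\omega\Big]-\sum_{l\le j}D\eta_l\;p_l(\eta+x). \]
The constant in brackets has order at least $U_j+u$, by (\ref{omega}) and (\ref{val}). The polynomial $q'$ vanishes at $0$, and satisfies $\ord\partial_lq'(0)\ge U_l$ and $\mathrm{pr}_i(q')\in\mathcal M_i'$. Hence
\[ \pi(N)\subset\mathcal L+\sum_{l\le j}\OO'\pi(p_l). \]

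Now $p_l(\eta)=\omega_l'-\omega_l$ has order at least $U_j$, and $U\ge u$. So $s^U\pi(p_l)\in\mathcal L$, and the module on the right has colength at least $\col(\mathcal L)-jU$. Lemma \ref{slice} gives
\[ U_j+u+\sum_{l\le j,\ l\ne r}\min(U,U_l)+\ell_i(U)-jU\le W+\delta_j(W)+\ell_j(W), \]
which implies (\ref{T}).
\end{proof}

\begin{proof}[Proof of (\ref{S})]
Let $g=\min(w_{k,i},U_l-u)$. We may assume $g>0$. Then there is $r\le i$ such that the $r$-th component of $v_k$ has order $0$, and so $\ord\eta_r=u$.

Take $j=k$, and let $N$ be generated by the $\partial_{\mu_a}(P_\phi)$ alone. Then $\col_u(N)\le(k+1)u+\ell_k(u)$. Apply Lemma \ref{slice} with $\zeta=\eta_r$, $m=1$ and
\[ \pi(p)=\Big(p(\eta),\ \big(\partial_\nu p(\eta)\big)_{\nu\le l,\ \nu\ne r}\Big). \]
For $q=D(P_\phi)$, formula (\ref{move}) gives
\[ q(\eta)=D\big(P_\phi(\eta)\big)-D\eta\cdot\omega',\qquad \partial_\nu q(\eta)=D\omega'_\nu-(Q'D\eta)_\nu . \]
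The vectors $s^uv_k$ and $D\eta$ lie in $\Lambda_k$ and have order at least $u$. Their components of index greater than $i$ have order at least $u+g$. Also $\ord\omega_\nu\ge u+g$ for $\nu\le l$, and $\ord\omega_\nu\ge u-\kappa$ for $\nu\le k$. With (\ref{val}), this gives $\ord q(\eta)\ge2u+g-\kappa$.

Modulo $s^{u+g}$, the vector $D\eta$ is an $\OO'$-combination of $s^uv_k'$ and of the $i-1$ vectors $s^ue_\nu$ with $\nu\le i$, $\nu\ne r$. By (\ref{ker}), the first $l$ components of $s^uQ'v_k'$ have order at least $u+g$. So $\pi(N)$ lies in the module generated by
\[ \mathcal L=s^{2u+g-\kappa}\OO'\oplus s^{u+g}(\OO')^{l-1} \]
and by $i-1$ vectors whose multiples by $s^g$ belong to $\mathcal L$. Lemma \ref{slice} gives
\[ 2u+g-\kappa+(l-1)(u+g)-(i-1)g\le(k+1)u+\ell_k(u), \]
which is (\ref{S}).
\end{proof}

\section{Examples}\label{appB}

\begin{proof}[Proof of Proposition \ref{examples}]
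In both cases take $f=\lambda\sin2\pi\theta_1$, where $\lambda$ is the positive multiple of $\eps$ for which $|f|_\sigma=\eps$. The actions $I_2,\dots,I_n$ are then constant.

(i) The function $h_*+q$ is a polynomial in $I_1$ of degree at most $n-1$. For $1\le m\le n-1$, its coefficient of $I_1^m$ is $I_{m+1}$ plus a small polynomial in $I_2,\dots,I_n$. By the implicit function theorem, these $n-1$ coefficients vanish together at a point close to $0$. For these values of $I_2,\dots,I_n$, there is a solution with $\theta_1=0$ and $I_1=-2\pi\lambda t$.

(ii) For $h=h_*+I_1^{n+1}$, the map $I\mapsto(\partial_1^mh(I))_{1\le m\le n}$ vanishes at $0$ and has an invertible differential there. For every nearby $h$, it therefore vanishes at some $I^*$ close to $0$, and
\[ h(I^*+ye_1)-h(I^*)=O(|y|^{n+1}). \]
Start at $I=I^*$ and $\theta_1=0$, and write $I(t)=I^*+y(t)e_1$. For a small constant $c>0$, as long as $|y|\le c\,\eps^{1/(n+1)}$, conservation of energy gives $|\sin2\pi\theta_1|\le1/2$, and hence $\dot y\le-\pi\lambda$. So $|y|$ reaches $c\,\eps^{1/(n+1)}$ in a time $O(1/\eps)$.
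\end{proof}

\end{document}
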